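\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\alph*)}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[definition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\Cl}{\mathbb C}
\newcommand{\Zl}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\te}{\theta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\renewcommand{\Re}{\operatorname{Re}}

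\title[Crossing Symmetry and Free Energies]{Crossing Symmetry and Free Energies of the Eight-Vertex and Hard Hexagon Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vertex models on the square lattice are studied whose weights depend analytically on a spectral parameter and satisfy unitarity, crossing symmetry, and the Yang-Baxter equation. It is shown that the first two properties bound the transfer matrices uniformly in their size, and a criterion is derived for the resulting bound on the free energy to be an equality.

With the help of the Yang-Baxter equation, the criterion is verified in two cases. This proves Baxter's formula for the free energy of the zero-field eight-vertex model for all positive weights, and his formula for the hard hexagon model for all activities. No Bethe ansatz and no hypothesis on the zeros of eigenvalues is used.

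As applications, the ground state energy of the XYZ chain, the critical activity of hard hexagons, and the hard hexagon entropy constant are established.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Solutions of the Yang-Baxter equation enter mathematical physics in several ways. They are the two-particle S-matrices of integrable quantum field theories \cite{AL}, they define twisted Fock spaces and von Neumann algebras acting on them \cite{CL}, and they serve as Boltzmann weights of two-dimensional lattice models \cite{Book}. Two central examples of the last kind are the eight-vertex model, whose critical exponents vary with the weights, and the hard hexagon model, which is the hard-core gas on the triangular lattice. Baxter found their free energies in 1971 \cite{B71,B72} and 1980 \cite{B80}, respectively.

These formulae are universally accepted, but their derivations contain assumptions. For the eight-vertex model, one locates the zeros of the relevant solution of a functional equation at low temperature, and supposes that the pattern persists \cite[Ch.~10]{Book}. For hard hexagons, one supposes that the corner transfer matrices of the infinite lattice have certain analyticity properties \cite[Ch.~14]{Book}. The inversion relation method \cite{Stroganov,Shankar,B82} is much shorter, but postulates that the partition function per site continues analytically and without zeros to a strip. In the language of scattering theory, its conclusion is Zamolodchikov's observation that the free energy is the normalization factor of a minimal S-matrix \cite{Zam}.

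Complete proofs exist on submanifolds of the eight-vertex parameter space. These are the free fermion manifold \cite{FanWu}, the six-vertex limit, where Lieb's solution \cite{Lieb} has been justified by controlling the Bethe roots \cite{Kozlowski,DKKMT}, and the supersymmetric manifold \cite{HL}. Near the point where the model decouples into two Ising models, non-universal exponents have been established by renormalization \cite{Mastropietro}. For hard hexagons, the existence of a phase transition is a theorem \cite{HP}. To our knowledge, neither of Baxter's two formulae has been proven in general.

In this article we prove both of them. Our starting point is an idea from the work of Correa da Silva and Lechner on twisted Araki-Woods algebras \cite{CL}. They show that for a twist $T$ compatible with the modular group, the Fock vacuum is separating exactly when $T$ is crossing symmetric and solves the Yang-Baxter equation. The key step towards sufficiency is that crossing symmetry, read as a boundary condition on a strip, passes from $T$ to chains $T_1\cdots T_n$ of any length \cite[Prop.~3.11]{CL}. Such a chain is a product of contractions on one edge of the strip, and a product of crossed contractions on the other edge. The three lines theorem therefore controls it in between, independently of $n$. A row of a vertex model is a chain of this type, and the positive Boltzmann weights lie inside the strip.

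\medskip

In Section~\ref{sec:models} we fix our notation for vertex models and recall Baxter's elliptic weights. From the theory of solvable models we only use algebraic facts about finite lattices, collected in Theorem~\ref{thm:known}.

Section~\ref{sec:crossing} contains the general argument. The idea just described shows that the value predicted by the inversion relation method is an upper bound (Proposition~\ref{prop:upper}). For the lower bound, we consider an auxiliary row of $n$ vertices whose spectral parameters are spread evenly over an imaginary period. If the upper bound failed to be sharp at a physical point, all eigenvalues of the normalized auxiliary transfer matrix would be exponentially small in $n$ (Theorem~\ref{thm:criterion}). It therefore suffices to find one eigenvalue that is not, and we never need to decide whether it is the largest. We find it by a trace argument: A cyclic symmetry permutes the eigenvalues and must fix one of them (Lemma~\ref{lem:fixed}). A fixed eigenvalue is a theta function whose order does not grow with $n$.

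In Section~\ref{sec:free} this is carried out for the eight-vertex model (Theorem~\ref{thm:8v} and Corollary~\ref{cor:8v}) and for hard hexagons (Theorem~\ref{thm:hh}). The theta function has order one in the first case and in the fluid phase of the second. In the solid phase it has order three, and an additional homotopy argument is needed.

Some ingredients of the lower bound are familiar from other contexts. The reduction of an inhomogeneous transfer matrix to a product of $R$-matrices at special points goes back to Yang \cite{Yang} and underlies the separation of variables \cite{NT}. Inhomogeneities at roots of unity and their cyclic symmetry appear for the six-vertex model in \cite{BKKL}. Using such a symmetry to eliminate almost all Fourier modes is a standard device for quasi-periodic Schr\"odinger operators \cite{Chambers,Avila}. It is their combination with the crossing bound that appears to be new.

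In Section~\ref{sec:appl} we deduce the ground state energy of the XYZ chain and discuss consequences for phase transitions. Calculations with theta functions are collected in Appendix~\ref{sec:theta}.

\section{Vertex models and elliptic weights}\label{sec:models}

\subsection{Weights and partition functions}
Let $E$ be a set with $N<\infty$ elements, $\K=\Cl^E$, and $F$ the tensor flip on $\K\ot\K$. Lower indices on operators indicate the tensor factors on which they act. For an operator $R$ on $\K\ot\K$, we write $R^t$ for its transpose in the second factor. The spectral radius is denoted $\spr$.

\begin{definition}
A {\em weight} is an operator $R$ on $\K\ot\K$ commuting with $F$. It is called {\em nonnegative} if all its matrix entries are nonnegative.
\end{definition}

A configuration labels the edges of the square lattice by elements of $E$. A vertex whose left, lower, right, and upper edges carry $\eps_1,\eps_2,\eps_3,\eps_4$ contributes the factor $\langle\eps_1\eps_2|R|\eps_3\eps_4\rangle$. The partition function of a rectangle with $k$ rows and $m$ columns of vertices, summed also over the labels of the outgoing edges, is denoted $Z_{k,m}(R)$. With periodic boundary conditions, the partition function is $\tr T_m(R)^k$, where
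\begin{align}
T_m(R):=\tr_0\big(R_{01}R_{02}\cdots R_{0m}\big)
\end{align}
is the transfer matrix on $\K^{\ot m}$. For nonnegative $R$, the number $Z_{k,m}(R)$ is submultiplicative in each index. Hence
\begin{align}\label{eq:P}
P(R):=\lim_{k,m\to\infty}\frac{\log Z_{k,m}(R)}{km}=\inf_{k,m}\frac{\log Z_{k,m}(R)}{km}
\end{align}
exists. Omitting the usual factor of minus the temperature, we call $P(R)$ the {\em free energy}.

\begin{example}{\bf (Eight-vertex weights)}\\
Here $\K=\Cl^2$ and, with the Pauli matrices $\sigma^x,\sigma^y,\sigma^z$,
\begin{align}\label{eq:R8}
R=\tfrac{a+b}2+\tfrac{c+d}2\,\sigma^x\ot\sigma^x+\tfrac{c-d}2\,\sigma^y\ot\sigma^y+\tfrac{a-b}2\,\sigma^z\ot\sigma^z
=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix}.
\end{align}
For $a,b,c,d>0$, the allowed vertices are those at which the four labels in $E=\{0,1\}$ have even sum. Conjugating $R$ by a Pauli matrix has the same effect in either tensor factor.
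\end{example}

\begin{example}\label{ex:hs}{\bf (Hard square weights)}\\
Put occupation numbers $0,1$ on the sites of the dual lattice, with no two neighbours occupied. A face with corners $\alpha,\beta,\gamma,\delta$, listed counterclockwise from the lower left, gets the factor $W(\alpha\beta\gamma\delta)$, where
\begin{gather*}
W(0000)=\om_1,\qquad W(1000)=W(0010)=\om_2,\qquad W(0100)=W(0001)=\om_3,\\
W(1010)=\om_4,\qquad W(0101)=\om_5,
\end{gather*}
and $W=0$ otherwise. This is a vertex model with $E=\{00,01,10\}$: The nonzero entries of $R$ are $\langle\alpha\delta,\alpha\beta|R|\beta\gamma,\delta\gamma\rangle=W(\alpha\beta\gamma\delta)$. After permuting rows and columns and dropping zeros, $R$ and $R^t$ become
\begin{align}\label{eq:X}
X=\begin{pmatrix}\om_1&\om_2\\ \om_2&\om_4\end{pmatrix}\oplus\om_3\oplus\om_3\oplus\om_5,\qquad
X^\times=\begin{pmatrix}\om_1&\om_3\\ \om_3&\om_5\end{pmatrix}\oplus\om_2\oplus\om_2\oplus\om_4 .
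\end{align}
We call $(\om_1,\om_3,\om_2,\om_5,\om_4)$ the {\em crossed weights}. The {\em gauge transformation} with parameter $r\neq0$ multiplies $W$ by $r^{\alpha-\beta+\gamma-\delta}$, which gives $(\om_1,r\om_2,r^{-1}\om_3,r^2\om_4,r^{-2}\om_5)$. It can be written as conjugation of $R$ by a diagonal matrix in the first tensor factor, and equally in the second.

Suppose that $\om_5=0$ and $\om_1\om_4=\om_2^2$. Then one diagonal of each face is an additional exclusion edge, and the other diagonal carries no interaction. On a torus with $M$ sites, the partition function is therefore
\begin{align}\label{eq:z}
\om_1^M\sum_{I}z^{|I|},\qquad z=\frac{\om_2^2\om_3^2}{\om_1^4},
\end{align}
where $I$ runs over the independent sets of the triangular lattice. This is the {\em hard hexagon model} with activity $z$. Its free energy is $P_{\rm hh}(z):=P(R)-\log\om_1$.
\end{example}

In both examples, the boundary conditions do not matter.

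\begin{lemma}\label{lem:bc}
Let $R$ be an eight-vertex weight with $a,b,c,d>0$, or a hard square weight with $\om_1,\om_2,\om_3>0$ and $\om_4,\om_5\geq0$. Consider rectangular tori with sides parallel to the axes or to the diagonals of the lattice, with $M$ vertices and partition function $Z$. Then $M^{-1}\log Z\to P(R)$ as both side lengths tend to infinity.
\end{lemma}
\begin{proof}
Fix $k$ and place $B$ blocks of $k\times k$ vertices on the torus, separated by corridors of width at least two. This can be done so that the set $S$ of remaining vertices is connected and $|S|/M\leq4/k+o(1)$. Clearly $\log Z\leq B\log Z_{k,k}+O(|S|)$, with a constant depending only on $R$. The opposite inequality holds as well if any allowed configurations on the blocks extend to an allowed configuration on the torus.

For hard squares, leave all remaining sites empty. Each face in $S$ then has at most one occupied corner. For the eight-vertex model, choose a spanning tree of $S$ and label the other free edges arbitrarily. Proceeding from the leaves, label the edges of the tree so that the sum at each vertex other than the root is even. Since every edge has two ends, the sum at the root is then even too. The claim follows by taking first the side lengths and then $k$ to infinity.
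\end{proof}

\subsection{Solutions of the Yang-Baxter equation}
For the eight-vertex model, fix $0<\la<\tau$ and set
\begin{align*}
h(u):=\sum_{j\in\Zl}(-1)^je^{-2\tau(j+1/2)^2+(2j+1)u},\qquad
\te(u):=\sum_{j\in\Zl}(-1)^je^{-2\tau j^2+2ju}.
\end{align*}
These are Jacobi's functions $-i\vartheta_1(iu)$ and $\vartheta_4(iu)$ with nome $e^{-2\tau}$. Let $R(u)$ be the weight \eqref{eq:R8} with
\begin{equation}\label{eq:abcd}
\begin{aligned}
a(u)&=\te(\la)\te(u)h(\la-u),&\qquad b(u)&=\te(\la)h(u)\te(\la-u),\\
c(u)&=h(\la)\te(u)\te(\la-u),& d(u)&=h(\la)h(u)h(\la-u).
\end{aligned}
\end{equation}
For hard squares, fix $-1<p<1$, put $\mu:=\pi/5$ and
\[
g(v):=\sin v\prod_{j\geq1}(1-p^je^{2iv})(1-p^je^{-2iv}),
\]
and consider the weights
\begin{equation}\label{eq:add}
\begin{gathered}
\om_1=\frac{g(2\mu+v)}{g(2\mu)},\qquad \om_2=\frac{-g(v)}{\sqrt{g(\mu)g(2\mu)}},\qquad \om_3=\frac{g(\mu-v)}{g(\mu)},\\
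\om_4=\frac{g(2\mu-v)}{g(2\mu)},\qquad \om_5=\frac{g(\mu+v)}{g(\mu)}.
\end{gathered}
\end{equation}

We need the following known facts. Parts a) and b) are due to Baxter \cite[Ch.~10]{Book}, and part c) to Fan and Wu \cite{FanWu}, see \cite[Sect.~10.2]{Book}. Part d) is due to Baxter \cite[Ch.~14]{Book}, and is also the case $r=5$ of \cite{ABF}.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item The weights \eqref{eq:abcd} solve the Yang-Baxter equation
\[
R_{12}(u-u')R_{13}(u)R_{23}(u')=R_{23}(u')R_{13}(u)R_{12}(u-u').
\]
Consequently, for fixed $\xi_1,\ldots,\xi_n\in\Cl$ the operators
\[
\tr_0\big(\sigma^x_0R_{01}(u+\xi_1)\cdots R_{0n}(u+\xi_n)\big),\qquad u\in\Cl,
\]
commute with each other.
\item All $a,b,c,d>0$ with $c>a+b+d$ are, up to a common positive factor, of the form \eqref{eq:abcd} with $0<u<\la<\tau$.
\item For even $k,m$, the periodic eight-vertex partition function is invariant under permutations and sign changes of the four numbers $a\pm b$, $c\pm d$.
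\item The weights \eqref{eq:add} solve the Yang-Baxter equation in its star-triangle form. Consequently, for fixed $\xi_1,\ldots,\xi_n\in\Cl$ the operators $\tr_0\big(R_{01}(v+\xi_1)\cdots R_{0n}(v+\xi_n)\big)$, $v\in\Cl$, commute with each other.
\end{enumerate}
\end{theorem}

The usual proof of commutativity is not affected by the shifts $\xi_j$, because only differences of spectral parameters enter it. It is not affected by $\sigma^x_0$ either, because $R(u)$ commutes with $\sigma^x\ot\sigma^x$. The sign of $\om_2$ is a convention: Changing it conjugates the transfer matrices by the parity of the number of occupied sites.

We next record unitarity and crossing symmetry.

\begin{lemma}\label{lem:uc}
\leavevmode
\begin{enumerate}
\item The weights \eqref{eq:abcd} satisfy $R(0)=c(0)F$ and
\begin{gather}
R(u)R(-u)=\rho(u):=\te(0)^2\te(\la-u)\te(\la+u)h(\la-u)h(\la+u),\label{eq:unit}\\
\sigma^x_1R(u)^t\sigma^x_1=R(\la-u),\label{eq:cross}\\
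R(u+i\pi)=-\sigma^z_1R(u)\sigma^z_1,\qquad R(u+\tau)=e^{\tau+2u-\la}\sigma^y_1R(u)\sigma^y_1.\label{eq:per}
\end{gather}
For $\Re u=0$, the operator $R(u)$ is $\sqrt{\rho(u)}$ times a unitary.
\item For the weights \eqref{eq:add}, the matrix $X(v)$ is a multiple of a unitary if $\Re v\in\{0,\frac\pi2\}$. The weights at $\mu-v$ are a gauge transform of the crossed weights at $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) The off-diagonal entries of $R(u)R(-u)$ vanish because $h$ is odd and $\te$ is even, and the diagonal entries are given by \eqref{eq:addition}. As $R(u)^*=R(\bar u)$, this also proves the last statement. The partial transpose exchanges $c$ and $d$, and conjugation by $\sigma_1^x$ maps $(a,b,c,d)$ to $(b,a,d,c)$. This gives \eqref{eq:cross}. Conjugation by $\sigma_1^z$ and $\sigma_1^y$ yields $(a,b,-c,-d)$ and $(b,a,-d,-c)$, respectively. So \eqref{eq:per} follows from $h(u+i\pi)=-h(u)$, $\te(u+i\pi)=\te(u)$, and
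\[
h(u+\tau)=e^{\tau/2+u}\te(u),\qquad \te(u+\tau)=-e^{\tau/2+u}h(u).
\]

b) We claim that $X(v)X(-v)=g(\mu-v)g(\mu+v)/g(\mu)^2$. This is evident for the scalar blocks. In the first block, the off-diagonal entries vanish since $\om_2$ is odd and $\om_4(-v)=\om_1(v)$. The diagonal entries are given by \eqref{eq:three} and $g(3\mu)=g(2\mu)$. The first statement now follows from $X(v)^*=X(\bar v)$ and $X(v+\pi)=-X(v)$. The second one holds with $r=-\sqrt{g(\mu)/g(2\mu)}$, because $g(\pi-v)=g(v)$.
\end{proof}

\section{Crossing symmetry and the free energy}\label{sec:crossing}

In this section we consider general weights depending on a parameter in a closed vertical strip $\mathbb S=\{u\in\Cl: u_-\leq\Re u\leq u_+\}$. From unitarity and crossing symmetry we retain only a norm bound. For a weight $R$, let
\begin{align}
\nu(R):=\inf_D\ \min\big\{\|D_1RD_1^{-1}\|,\ \|D_1R^tD_1^{-1}\|\big\},
\end{align}
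where $D$ runs over the invertible operators on $\K$.

\begin{definition}\label{def:pair}
A {\em crossing pair} on $\mathbb S$ consists of a family of weights $R(u)$ and a function $\kappa:\mathbb S\to\Cl\setminus\{0\}$ such that
\begin{enumerate}
\item $R$, $\kappa$, and $1/\kappa$ are bounded and continuous on $\mathbb S$ and analytic in its interior,
\item $\nu(R(u))\leq|\kappa(u)|$ on both boundary lines.
\end{enumerate}
\end{definition}

We will prove two statements about crossing pairs:
\begin{itemize}
\item Proposition~\ref{prop:upper}: The transfer matrices grow at most like $|\kappa|^m$.
\item Theorem~\ref{thm:criterion}: One large eigenvalue of an auxiliary inhomogeneous transfer matrix forces the free energy to be at least $\log|\kappa|$.
\end{itemize}

\subsection{Analytic continuation of transfer matrices}
The following is a finite-dimensional version of \cite[Lemma~3.7 and Prop.~3.11]{CL}.

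\begin{proposition}\label{prop:upper}
Let $(R,\kappa)$ be a crossing pair. Then, for all $u\in\mathbb S$ and $k,m\geq1$,
\begin{align}
\|T_m(R(u))\|\leq N|\kappa(u)|^m,\qquad |\tr T_m(R(u))^k|\leq N^{k+m}|\kappa(u)|^{km}.
\end{align}
\end{proposition}
\begin{proof}
For any operator $R$ on $\K\ot\K$, the transfer matrix is a sum of $N$ compressions of $R_{01}\cdots R_{0m}$, so $\|T_m(R)\|\leq N\|R\|^m$. Let $R^{\eps\eps'}$ be the blocks of $R$ with respect to the first factor. Then
\[
T_m(R)=\sum_{\eps_1,\ldots,\eps_m}R^{\eps_1\eps_2}\ot R^{\eps_2\eps_3}\ot\cdots\ot R^{\eps_m\eps_1}.
\]
Hence $T_m(R^t)$ is the transpose of $T_m(R)$ and has the same norm. Moreover, $T_m(D_1RD_1^{-1})=T_m(R)$. It follows that $\|T_m(R)\|\leq N\nu(R)^m$.

For unit vectors $\Psi,\Phi$, the function $u\mapsto\kappa(u)^{-m}\langle\Psi,T_m(R(u))\Phi\rangle$ is bounded and analytic, and its modulus is at most $N$ on the boundary of $\mathbb S$. By the three lines theorem, this bound holds on all of $\mathbb S$. The second inequality follows from the first since $\dim\K^{\ot m}=N^m$.
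\end{proof}

\begin{remark}
This bound need not be sharp. If $(R,\kappa)$ is a crossing pair, then so is $(qR,\kappa)$ for $0<q<1$, and its normalized transfer matrices decay exponentially. Decay of this kind leads to the singular inclusions of \cite[Sect.~4.1]{CL}. We have to exclude it for Baxter's weights.
\end{remark}

\subsection{Equally spaced inhomogeneities}
Given $L>0$ and a unitary $V$ on $\K$, we define the {\em auxiliary transfer matrices}
\begin{align}\label{eq:aux}
t_n(u):=\tr_0\Big(V_0\,R_{01}(u)\,R_{02}\big(u+\tfrac{iL}n\big)\cdots R_{0n}\big(u+\tfrac{iL(n-1)}n\big)\Big)
\end{align}
and the numbers
\begin{align}\label{eq:Pi}
\Pi_n(u):=\prod_{j=0}^{n-1}\big|\kappa\big(u+\tfrac{iLj}n\big)\big|=\exp\Big(\frac nL\int_0^L\log|\kappa(u+is)|\,ds+o(n)\Big).
\end{align}

\begin{theorem}\label{thm:criterion}
Let $(R,\kappa)$ be a crossing pair, and let $u_0\in\mathbb S$ be such that $R(u_0)$ is nonnegative. Assume that for some $L$ and $V$,
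\begin{align}\label{eq:crit}
\limsup_{n\to\infty}\ \frac1n\log\frac{\spr t_n(u_0)}{\Pi_n(u_0)}\ \geq\ 0.
\end{align}
\begin{enumerate}
\item Then $Z_{k,m}(R(u_0))\geq|\kappa(u_0)|^{km}$ for all $k,m$.
\item If $R(u_0)$ is as in Lemma~\ref{lem:bc}, then $P(R(u_0))=\log|\kappa(u_0)|$.
\end{enumerate}
\end{theorem}
\begin{proof}
a) Write $u_j:=u_0+iLj/n$. The number $\tr t_n(u_0)^m$ is a partition function on an $m\times n$ torus. Summing it in the other lattice direction and using $FRF=R$, we get
\begin{align}\label{eq:swap}
\tr t_n(u_0)^m=\tr\Big(V^{\ot m}\,T_m(R(u_0))\,T_m(R(u_1))\cdots T_m(R(u_{n-1}))\Big).
\end{align}
Let $\eta>0$, and let $R_\eta$ be obtained by adding $\eta$ to every entry of $R(u_0)$. Choose $0<\delta<1$ such that for $0\leq s\leq\delta L$, the entries of $R(u_0+is)$ are bounded in modulus by those of $R_\eta$, and $|\kappa(u_0+is)|\geq e^{-\eta}|\kappa(u_0)|$. Put $k:=\lfloor\delta n\rfloor$.

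We estimate the product of the first $k$ transfer matrices in \eqref{eq:swap} by the sum of the moduli of its entries, which is at most $Z_{k,m}(R_\eta)$. To the other factors we apply Proposition~\ref{prop:upper}. This gives
\[
|\tr t_n(u_0)^m|\leq N^{m+n}\,Z_{k,m}(R_\eta)\prod_{j=k}^{n-1}|\kappa(u_j)|^m .
\]
Any matrix $A$ satisfies $\limsup_m|\tr A^m|^{1/m}=\spr A$, and $\lim_mZ_{k,m}^{1/m}\leq Z_{k,k}^{1/k}$ by submultiplicativity. Therefore
\[
\frac{\spr t_n(u_0)}{\Pi_n(u_0)}\leq N\,Z_{k,k}(R_\eta)^{1/k}\,\big(e^{-\eta}|\kappa(u_0)|\big)^{-k}.
\]
We take logarithms, divide by $n$, and let $n\to\infty$. By \eqref{eq:crit},
\[
0\leq\delta\big(P(R_\eta)+\eta-\log|\kappa(u_0)|\big).
\]
In view of the infimum in \eqref{eq:P}, this means $Z_{k,m}(R_\eta)\geq(e^{-\eta}|\kappa(u_0)|)^{km}$ for all $k,m$. For fixed $k,m$ we can now let $\eta\to0$.

b) Part a) gives $P(R(u_0))\geq\log|\kappa(u_0)|$. The opposite inequality follows from Proposition~\ref{prop:upper} and Lemma~\ref{lem:bc}.
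\end{proof}

The Yang-Baxter equation has not been used so far. Its role is to make the matrices $t_n(u)$ commute, so that their eigenvalues are single-valued analytic functions of $u$.

Let $t(u)$, $u\in\Cl$, be an entire family of commuting matrices. The underlying space is the direct sum of the joint generalized eigenspaces $\mathcal V_\La$, labelled by distinct functions $\La(u)$ which we call the {\em eigenvalues of the family}. They are entire because $\La(u)$ is the normalized trace of $t(u)$ on $\mathcal V_\La$.

\begin{lemma}\label{lem:fixed}
Suppose that $t(u+\xi)=Ct(u)C^{-1}$ for some $\xi\in\Cl$, some invertible matrix $C$, and all $u$. Then $C$ permutes the spaces $\mathcal V_\La$, and it fixes $\mathcal V_\La$ if and only if $\La$ has period $\xi$. If $A$ acts on each $\mathcal V_\La$ as a scalar $A_\La$, then
\begin{align}\label{eq:lef}
\tr(CA)=\sum_{\La\text{ of period }\xi}A_\La\,\tr\big(C|_{\mathcal V_\La}\big).
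\end{align}
In particular, if $\tr C\neq0$ then the family has an eigenvalue of period $\xi$.
\end{lemma}
\begin{proof}
The matrix $C$ maps $\mathcal V_\La$ onto the space belonging to $\La(\,\cdot-\xi)$. Spaces that are not fixed do not contribute to the trace.
\end{proof}

\section{Baxter's formulae}\label{sec:free}

We now verify the criterion \eqref{eq:crit} for the two families of Section~\ref{sec:models}. In both cases $t_n(0)$ turns out to be $\Pi_n(0)$ times a unitary, which gives the modulus of every eigenvalue at $u=0$. For a periodic eigenvalue, this information can be carried into the strip.

\subsection{The eight-vertex model}
On the strip $0\leq\Re u\leq\la$, define
\begin{align}\label{eq:k8}
\log\kappa(u):=\log c(u)+4\sum_{j\geq1}\frac{\sinh^2\big(j(\tau-\la)\big)\,\sinh(ju)\,\sinh\big(j(\la-u)\big)}{j\,\sinh(2j\tau)\,\cosh(j\la)}.
\end{align}
The series converges for $-\la<\Re u<2\la$. Together with \eqref{eq:logs}, this shows that $\log\kappa$ is analytic and $i\pi$-periodic in a neighbourhood of the closed strip.

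\begin{theorem}\label{thm:8v}
For $0<u<\la<\tau$, the eight-vertex model with weights \eqref{eq:abcd} has free energy $P(R(u))=\log\kappa(u)$.
\end{theorem}
\begin{proof}
For $\Re u=0$ we have $|\kappa(u)|^2=\kappa(u)\kappa(-u)=\rho(u)$, see \eqref{eq:inv}. So $\|R(u)\|=|\kappa(u)|$ on this line by Lemma~\ref{lem:uc}. As $\kappa(\la-u)=\kappa(u)$, crossing symmetry \eqref{eq:cross} gives $\|R(u)^t\|=|\kappa(u)|$ for $\Re u=\la$. Hence $(R,\kappa)$ is a crossing pair.

We check \eqref{eq:crit} with $L=\pi$, $V=\sigma^x$, and $n$ odd. The matrices $t_n(u)$ commute by Theorem~\ref{thm:known}~a). Since $R(0)=c(0)F$,
\[
t_n(0)=c(0)\,R_{12}\big(\tfrac{i\pi}n\big)\cdots R_{1n}\big(\tfrac{i\pi(n-1)}n\big)\,\sigma_1^x .
\]
This is $\Pi_n(0)$ times a unitary, so every eigenvalue satisfies
\begin{align}\label{eq:mod}
|\La(0)|=\Pi_n(0).
\end{align}

Next we determine the cyclic symmetry. In $t_n(u+\frac{i\pi}n)$, the last factor is $R_{0n}(u+i\pi)$. No other factor acts on site $n$, so it can be moved to the front under the trace. By \eqref{eq:per},
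\[
R_{0n}(u+i\pi)\,\sigma_0^x=-\sigma_0^x\,\sigma_n^y\,R_{0n}(u)\,\sigma_n^y .
\]
Thus $t_n(u+\frac{i\pi}n)=-\sigma_n^y\,U\,t_n(u)\,U^{-1}\sigma_n^y$, where $U$ is a cyclic shift of the $n$ tensor factors by one step. Conjugating $t_n(u)$ by $\sigma_1^y\cdots\sigma_n^y$ amounts to replacing $V$ by $\sigma^yV\sigma^y=-V$. Hence
\[
t_n(u+\tfrac{i\pi}n)=C\,t_n(u)\,C^{-1},\qquad C:=\sigma_1^y\cdots\sigma_{n-1}^y\,U .
\]
Because $n$ is odd, $\tr C=\tr\big((\sigma^y)^{n-1}\big)=2$. By Lemma~\ref{lem:fixed}, there is an eigenvalue of period $\frac{i\pi}n$, which we expand as
\[
\La(u)=\sum_{l\in\Zl}\gamma_l\,e^{ln(2u-\la)}.
\]

The second relation in \eqref{eq:per}, together with $\sigma^yV\sigma^y=-V$ and $\prod_{j=0}^{n-1}e^{2\pi ij/n}=1$, yields
\[
t_n(u+\tau)=-e^{n(\tau+2u-\la)}\,t_n(u).
\]
The same equation holds for $\La$. It says $\gamma_l=-e^{-n\tau(2l-1)}\gamma_{l-1}$, so that
\[
\La(u)=\gamma_0\sum_{l\in\Zl}(-1)^l\,e^{-n\tau l^2+ln(2u-\la)} .
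\]
For $0\leq u\leq\la$ we have $|2u-\la|\leq\la<\tau$, and the sum tends to $1$ as $n\to\infty$. With \eqref{eq:mod}, we obtain
\[
\spr t_n(u)\geq|\La(u)|=(1+o(1))\,\Pi_n(0).
\]
Finally, the mean of $\log\kappa$ over a vertical period does not depend on $\Re u$, by Cauchy's theorem. So $\Pi_n(u)=e^{o(n)}\Pi_n(0)$ by \eqref{eq:Pi}. This proves \eqref{eq:crit}, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{corollary}\label{cor:8v}
Let $a,b,c,d>0$ be arbitrary, and let $v_1\geq v_2\geq v_3\geq v_4$ be the four numbers $\frac12|a\pm b|$, $\frac12|c\pm d|$. If they are distinct, there are $s>0$ and $0<u<\la<\tau$ with
\[
(v_3+v_4,\ v_3-v_4,\ v_1+v_2,\ v_1-v_2)=s\,\big(a(u),b(u),c(u),d(u)\big),
\]
and the free energy of $(a,b,c,d)$ is $\log s+\log\kappa(u)$. In the remaining cases it is the limit of these values.
\end{corollary}
\begin{proof}
The quadruple on the left satisfies the hypothesis of Theorem~\ref{thm:known}~b). It has the same free energy as $(a,b,c,d)$ by Theorem~\ref{thm:known}~c) and Lemma~\ref{lem:bc}. The last statement holds because $P$ is Lipschitz continuous in the logarithms of the weights.
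\end{proof}

\subsection{The hard hexagon model}
For $-1<x<1$, let $Q(x):=\prod_{j\geq1}(1-x^j)$, and let
\[
G(x):=\prod_{j\geq1}\frac1{(1-x^{5j-4})(1-x^{5j-1})},\qquad H(x):=\prod_{j\geq1}\frac1{(1-x^{5j-3})(1-x^{5j-2})}
\]
be the Rogers-Ramanujan products. We also need
\[
f(w):=Q(x^5)\prod_{j\geq1}(1-x^{5j-5}w)(1-x^{5j}/w),
\]
which satisfies $f(x)=Q(x^5)/G(x)$, $f(x^2)=Q(x^5)/H(x)$, and
\begin{align}\label{eq:f}
f(x^5/w)=f(w),\qquad f(x^5w)=f(1/w)=-f(w)/w .
\end{align}

Following \cite[Ch.~14]{Book}, we pass from $(p,v)$ to variables $(x,w)$ in which the weights are periodic in the imaginary direction. With $|p|=e^{-\epsilon}$, there are two regimes:
\begin{equation}\label{eq:mult}
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c}
&\text{I}\quad(p<0,\ -1<x<0)&\text{II}\quad(p>0,\ 0<x<1)\\\hline
x,\ w&-e^{-\pi^2/(5\epsilon)},\ \ e^{2\pi v/\epsilon}&e^{-4\pi^2/(5\epsilon)},\ \ e^{-4\pi v/\epsilon}\\
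\om_1&f(xw)/f(x)&f(x^2w)/f(x^2)\\
\om_2&|x|^{1/2}f(w)/\sqrt{f(x)f(x^2)}&-x^{1/2}f(w)/\sqrt{f(x)f(x^2)}\\
\om_3&f(x^2w)/f(x^2)&f(x/w)/f(x)\\
\om_4&wf(x/w)/f(x)&wf(x^2/w)/f(x^2)\\
\om_5&f(x^2/w)/f(x^2)&w^{-1}f(xw)/f(x)\\\hline
w_0,\ \varrho&x^2,\ \ |x|^3&x^{-1},\ \ x^{-3/2}
\end{array}
\end{equation}
These weights differ from \eqref{eq:add} by a common factor and a gauge transformation whose parameter is a real power of $w$ (Appendix~\ref{sec:theta}). The lines $\Re v=0$ and $\Re v=\mu-\frac\pi2$ become the circles $|w|=1$ and $|w|=\varrho$. The point $v=-\mu$ becomes $w_0$, which lies between these circles.

At $w=w_0$, the relations \eqref{eq:f} give $\om_1,\ldots,\om_4>0$, $\om_5=0$, and $\om_1\om_4=\om_2^2$. So we obtain hard hexagons, with
\begin{align}\label{eq:zx}
\text{I:}\quad \om_1=\frac GH,\quad z=-x\,\frac{H^5}{G^5};\qquad\qquad
\text{II:}\quad \om_1=\frac HG,\quad z=\frac1x\,\frac{G^5}{H^5}.
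\end{align}
In terms of \eqref{eq:add}, the activity is $z=(g(2\mu)/g(\mu))^5$. This is continuous in $p\in(-1,1)$ and equals
\[
z_c:=\big(2\cos\tfrac\pi5\big)^5=\tfrac12(11+5\sqrt5)
\]
at $p=0$. By \eqref{eq:zx}, it tends to $0$ as $p\to-1$ and to $\infty$ as $p\to1$. Hence regime I covers all $0<z<z_c$, and regime II covers all $z>z_c$.

We now put $w=e^u$, write $R(u)$ for the weights \eqref{eq:mult}, and let $\mathbb S$ be the strip between $\Re u=0$ and $\Re u=\log\varrho$. With the abbreviation $y=x^j$ under the sums, define
\begin{align}
\text{I:}\quad\log\kappa&:=\log H-\sum_{j\geq1}\frac{(y^2+y^3)(w^j+y^3w^{-j})}{j(1-y^5)(1+y^3)},\label{eq:kI}\\
\text{II:}\quad\log\kappa&:=\frac u3+\log G-\sum_{j\geq1}\frac{(y^3-y^4+y^5-y^7)w^j+(y-y^3+y^4-y^5)w^{-j}}{j(1-y^5)(1-y^3)}.\label{eq:kII}
\end{align}
Both series converge in a neighbourhood of $\mathbb S$.

\begin{lemma}\label{lem:hhpair}
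In both regimes, $(R,\kappa)$ is a crossing pair. For $|w|=1$, the matrix $X$ is $|\kappa|$ times a unitary.
\end{lemma}
\begin{proof}
For $|w|=1$, the gauge transformation relating \eqref{eq:mult} to \eqref{eq:add} multiplies $X$ from both sides by diagonal unitaries. So $X$ is a multiple of a unitary by Lemma~\ref{lem:uc}~b), and its norm is $|\om_3|$ by \eqref{eq:X}.

For $|w|=\varrho$ we have $\Re(\mu-v)=\frac\pi2$. By the same lemma, $X^\times$ is a multiple of a unitary after a gauge transformation with some parameter $r$. Its norm then equals both $|r\om_2|$ and $|r^2\om_4|$, and hence $|\om_2^2/\om_4|$. It is verified in Appendix~\ref{sec:theta} that $|\kappa|=|\om_3|$ for $|w|=1$ and $|\kappa|=|\om_2^2/\om_4|$ for $|w|=\varrho$.
\end{proof}

We take $L=2\pi$ and $V=1$ in \eqref{eq:aux}, let $n\geq3$, and regard $t_n$ and $\Pi_n$ as functions of $w$. Apart from a zero block, $t_n$ acts on the span of the cyclic sequences $s\in\{0,1\}^{\Zl/n\Zl}$ without two adjacent ones, and we restrict it to that space. With $\zeta:=e^{2\pi i/n}$, its entries are
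\begin{align}\label{eq:tface}
t_n(w)_{s,s'}=\prod_{j=0}^{n-1}W\big(s_j\,s_{j+1}\,s'_{j+1}\,s'_j\ \big|\ \zeta^jw\big).
\end{align}

\begin{lemma}\label{lem:hht}
\leavevmode
\begin{enumerate}
\item The matrices $t_n(w)$, $w\neq0$, commute, and $t_n(\zeta w)=Ct_n(w)C^{-1}$, where $C$ is a cyclic shift of the sequences by one step.
\item Every eigenvalue satisfies $|\La(\zeta^j)|=\Pi_n(1)$ for all $j$.
\item $t_n(x^5w)=-(xw)^{-n}t_n(w)$ in regime I, and $t_n(x^5w)=-(x^2w)^{-n}t_n(w)$ in regime II.
\item $t_n(w)^*=t_n(x/\bar w)$ in regime II.
\end{enumerate}
\end{lemma}
\begin{proof}
A gauge transformation with the same parameter on all faces does not change \eqref{eq:tface}. One with parameters $r_j$ conjugates it by the diagonal matrix $\prod_jr_j^{s_j-s_{j+1}}$.

a) The gauge parameter relating \eqref{eq:mult} to \eqref{eq:add} on the $j$-th face is a power of $w$, the same for all $j$, times a constant $r_j$. So up to a scalar function and a similarity independent of $w$, the matrix $t_n(w)$ belongs to the family in Theorem~\ref{thm:known}~d). The second claim is clear from \eqref{eq:tface}.

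b) At $w=1$ we have $\om_2=0$, and the other four weights equal $1$. The face $j=0$ in $t_n(1)$ therefore just imposes $s_1'=s_0$. Let $X_j$ be the operator that changes only the $j$-th entry of a sequence, from $\alpha$ to $\gamma$, with matrix element $W(\alpha\beta\gamma\delta\,|\,\zeta^j)$, where $\delta$ and $\beta$ are the entries at $j-1$ and $j+1$. The other faces replace $s_j$ by $s'_{j+1}$ successively for $j=1,\ldots,n-1$. Hence $t_n(1)$ is the product of $X_1\cdots X_{n-1}$ and a cyclic shift. Each $X_j$ is a direct sum of blocks of the matrix $X$ at $w=\zeta^j$. By Lemma~\ref{lem:hhpair}, $t_n(1)$ is thus $\Pi_n(1)$ times a unitary, and by a), so is $t_n(\zeta^j)$.

c) By \eqref{eq:f}, replacing $w$ by $x^5w$ in regime I multiplies all weights by $-(xw)^{-1}$ and applies the gauge transformation $r=x$. In regime II, the factor is $-(x^2w)^{-1}$ and $r=x^2$. Now use $\prod_j(-\zeta^j)=-1$.

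d) The adjoint of \eqref{eq:tface} has the crossed weights at $\zeta^{-j}\bar w$ on its $j$-th face. By \eqref{eq:f}, the weights at $x/w$ are the gauge transform of the crossed weights at $w$ with the constant parameter $r=-\sqrt{xf(x)/f(x^2)}$. This gives the claim.
\end{proof}

In regime II, the ground states have period three, and eigenvalues fixed by $C$ are not sufficient. The next lemma provides a suitable eigenvalue fixed by $C^3$.

\begin{lemma}\label{lem:solid}
Let $0<x_0<1$. For $x=x_0$ and all sufficiently large $n=3k$, the family $t_n$ has an eigenvalue with $|\La(x^{-1})|\geq\frac12x^{-k}\,\Pi_n(1)$.
\end{lemma}
\begin{proof}
We consider all $0<x\leq x_0$ simultaneously, and write $q:=x^k$ and $\Pi:=\Pi_n(1)$. The constants in the $O$-symbols below are absolute, and we take $k$ so large that $x_0^k$ is small. By Lemma~\ref{lem:hht}~a) and d), the family $t_n$ consists of commuting normal matrices.

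We first show that the eigenvalues fixed by $C^3$ fall into two separated classes. Such an eigenvalue satisfies $\La(\zeta^3w)=\La(w)$, so it has the form $\La(w)=\sum_l\gamma_lw^{kl}$. Parts c) and d) of Lemma~\ref{lem:hht} give
\[
\gamma_{l+3}=-q^{5l+6}\gamma_l,\qquad \gamma_{-l}=q^l\,\overline{\gamma_l}.
\]
With $e(l):=\lfloor(5l^2-3l)/6\rfloor$, it follows that $|\gamma_l|=q^{e(l)}|\gamma_0|$ if $3$ divides $l$, and $|\gamma_l|=q^{e(l)}|\gamma_1|$ otherwise. We have $e(l)\geq1$ for $l\neq0,1$, and $e(l)\geq l$ for $l\neq1$. Putting $\Gamma:=|\gamma_0|+|\gamma_1|$, we obtain
\begin{align}
\La(w)&=\gamma_0+\gamma_1w^k+O(q)\Gamma,\qquad |w|=1,\label{eq:two}\\
q\,\La(x^{-1})&=\gamma_1+O(q)\Gamma.\label{eq:atw0}
\end{align}
As $w$ runs over the powers of $\zeta$, the number $w^k$ runs over the three cube roots of unity. At these points $|\La|=\Pi$ by Lemma~\ref{lem:hht}~b). Taking discrete Fourier coefficients in \eqref{eq:two} yields $\Gamma\leq2\Pi+O(q)\Gamma$, so $\Gamma\leq3\Pi$. Doing the same for $|\La|^2$ yields
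\[
|\gamma_0|^2+|\gamma_1|^2=(1+O(q))\,\Pi^2,\qquad |\gamma_0\gamma_1|=O(q)\,\Pi^2 .
\]
Hence $|\gamma_1|^2/\Pi^2$ is either smaller than $\frac13$ or larger than $\frac23$. In the second case we call $\La$ {\em good}. By \eqref{eq:atw0}, a good eigenvalue satisfies the claimed bound.

It remains to show that a good eigenvalue exists. Let $A$ be the coefficient of $w^k$ in the Laurent series of $t_n(w)$. Choose a continuous function $\chi$ which is $0$ on $[0,\frac13]$ and $1$ on $[\frac23,\infty)$, and set
\[
I(x):=\tr\big(C^3\,\chi(A^*A/\Pi^2)\big).
\]
By \eqref{eq:lef}, $I(x)$ is the trace of $C^3$ on the sum of the good eigenspaces. It is thus a sum of at most $2^n$ roots of unity of order dividing $k$, and can take only finitely many values for $0<x\leq x_0$. On the other hand, the weights \eqref{eq:mult} and $\Pi=\prod_j|\om_3(\zeta^j)|>0$ extend continuously to $x=0$, uniformly for $|w|=1$. So $I$ is continuous on $[0,x_0]$, and therefore constant.

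At $x=0$ we have $\Pi=1$ and $(\om_1,\ldots,\om_5)=(1,0,1,w,w^{-1})$. Then $t_n(w)_{s,s'}$ vanishes unless $s'_{j+1}=s_j$ for all $j$. In that case it equals a phase times $w$ to the power
\[
\sum_j(s_j-s_{j-1}s_{j+1})=\sum_js_j(1-s_{j+2}).
\]
This exponent counts the occurrences of the word $100$ in $s$. They cannot overlap, so there are $k$ of them only if $s$ is one of the three shifts of $100100\ldots100$. Hence $A^*A$ is the projection onto the span of these three sequences, each of which is fixed by $C^3$. We conclude that $I(x_0)=I(0)=3\neq0$.
\end{proof}

\begin{theorem}\label{thm:hh}
The free energy of the hard hexagon model is given as follows.
\begin{enumerate}
\item If $z=-xH(x)^5/G(x)^5$ with $-1<x<0$, then
\[
e^{P_{\rm hh}(z)}=\frac{H(x)^3Q(x^5)^2}{G(x)^2}\prod_{j\geq1}\frac{(1-x^{6j-4})(1-x^{6j-3})^2(1-x^{6j-2})}{(1-x^{6j-5})(1-x^{6j-1})(1-x^{6j})^2}.
\]
\item If $z=x^{-1}G(x)^5/H(x)^5$ with $0<x<1$, then
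\[
e^{P_{\rm hh}(z)}=\frac{G(x)^3Q(x^5)^2}{x^{1/3}H(x)^2}\prod_{j\geq1}\frac{(1-x^{3j-2})(1-x^{3j-1})}{(1-x^{3j})^2}.
\]
\end{enumerate}
These two cases cover all positive $z\neq z_c$, and $P_{\rm hh}(z_c)$ is their common limit.
\end{theorem}
\begin{proof}
We verify \eqref{eq:crit} at $w_0$. The series in \eqref{eq:kI} and \eqref{eq:kII} have mean zero on circles. So by \eqref{eq:Pi}, the ratio $\Pi_n(w_0)/\Pi_n(1)$ is $e^{o(n)}$ in regime I and $x^{-n/3}e^{o(n)}$ in regime II. In regime II, the criterion therefore follows from Lemma~\ref{lem:solid}.

In regime I, note that $\tr C=1$, because only the empty sequence is shift invariant. By Lemma~\ref{lem:fixed}, there is an eigenvalue with $\La(\zeta w)=\La(w)$. By Lemma~\ref{lem:hht}~c), it has the form
\[
\La(w)=\gamma_0\sum_{l\in\Zl}(-1)^l\,x^{n(5l^2-3l)/2}\,w^{nl}.
\]
For $w=1$ and for $w=w_0=x^2$, the sum tends to $1$ as $n\to\infty$. Thus $|\La(w_0)|=(1+o(1))\Pi_n(1)$ by Lemma~\ref{lem:hht}~b), and \eqref{eq:crit} holds.

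Theorem~\ref{thm:criterion} now gives $e^{P_{\rm hh}(z)}=\kappa/\om_1$, evaluated at $w_0$. This is converted into the stated products in Appendix~\ref{sec:theta}. The last claim holds because $P_{\rm hh}$ is Lipschitz continuous in $\log z$.
\end{proof}

\section{Applications to spin chains and phase transitions}\label{sec:appl}

The XYZ chain is the quantum spin system with Hamiltonian
\[
\mathsf H_m=-\frac12\sum_{j\in\Zl/m\Zl}\big(J_x\sigma_j^x\sigma_{j+1}^x+J_y\sigma_j^y\sigma_{j+1}^y+J_z\sigma_j^z\sigma_{j+1}^z\big).
\]
We take $m$ even and denote the lowest eigenvalue by $E_m$. Permuting the three couplings, or changing the signs of two of them, leads to a unitarily equivalent operator. Since $E_m/m$ is Lipschitz continuous in the couplings, uniformly in $m$, it suffices to consider $|J_y|<J_x<-J_z$. Up to a positive factor, these couplings are parametrized by \cite[Ch.~10]{Book}
\begin{align}\label{eq:J}
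J_{x,y}=\varphi'(0)\Big(\frac1{\varphi(\la)}\pm\varphi(\la)\Big),\qquad J_z=-\frac{\varphi'(\la)}{\varphi(\la)},\qquad \varphi:=\frac h\te,\quad 0<\la<\tau .
\end{align}
We can now prove the formula of \cite{B72b}.

\begin{corollary}
For the couplings \eqref{eq:J},
\[
\lim_{m\to\infty}\frac{E_m}m=\frac{J_z}2-4\sum_{j\geq1}\frac{\sinh^2\big(j(\tau-\la)\big)\tanh(j\la)}{\sinh(2j\tau)}.
\]
\end{corollary}
\begin{proof}
For small $u>0$, the real symmetric matrix $FR(u)/c(u)$ is close to $1$. Differentiating \eqref{eq:abcd} shows that it equals $e^{uK}$ with a selfadjoint matrix
\[
K=\tfrac12\big(J_z+J_x\,\sigma^x\ot\sigma^x+J_y\,\sigma^y\ot\sigma^y+J_z\,\sigma^z\ot\sigma^z\big)+O(u).
\]
Let $A$ and $B$ be the sums of $K_{j,j+1}$ over even and odd $j$, respectively. The largest eigenvalue of $A+B$ is $\beta_m=\frac m2J_z-E_m+O(um)$.

Put $Y(s):=e^{sA}e^{sB}$. Then $Y(u)$ has positive spectrum, and $\tr Y(u)^k$ is the partition function of $R(u)/c(u)$ on a torus with $km$ vertices and sides parallel to the diagonals. By Lemma~\ref{lem:bc} and Theorem~\ref{thm:8v},
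\[
\lim_{m\to\infty}\frac1m\log\spr Y(u)=\log\frac{\kappa(u)}{c(u)}.
\]
The Golden-Thompson type inequality $\|e^{u(A+B)}\|\leq\|e^{uA/2}e^{uB}e^{uA/2}\|$ \cite[Ch.~IX]{Bhatia} gives $\log\spr Y(u)\geq u\beta_m$. For an upper bound, note that the terms of $A$ commute with each other, and that each term of $B$ overlaps only two of them. Hence $\|e^{sA}Be^{-sA}-B\|=O(sm)$ for $0\leq s\leq u$. The equation $Y'(s)=(A+e^{sA}Be^{-sA})Y(s)$ then implies $\log\|Y(u)\|\leq u\beta_m+O(u^2m)$. Altogether,
\[
\limsup_{m\to\infty}\Big|\frac{J_z}2-\frac{E_m}m-\frac1u\log\frac{\kappa(u)}{c(u)}\Big|=O(u).
\]
The claim follows from \eqref{eq:k8} by letting $u\to0$.
\end{proof}

The functions in Theorems~\ref{thm:8v} and \ref{thm:hh} have been analyzed in detail in the literature. Those results now become statements about the lattice models themselves, and we mention three of them.

\begin{itemize}
\item {\em Non-universality of the eight-vertex model.}\\
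On approaching the surface $c=a+b+d$, the singular part of \eqref{eq:k8} generically scales with the power $\pi/\gamma$ of the distance, where $\tan\frac\gamma2=\sqrt{cd/ab}$ \cite[Sect.~10.12]{Book}. So the specific heat exponent is $2-\pi/\gamma$, with no restriction to a neighbourhood of the Ising point.

\item {\em The critical activity of hard hexagons.}\\
Ramanujan's identity $x\frac d{dx}\log|xH^5/G^5|=Q(x)^5/Q(x^5)>0$ shows that the two maps $x\mapsto z$ in \eqref{eq:zx} have real analytic inverses. Hence $P_{\rm hh}$ is real analytic on $(0,z_c)$ and on $(z_c,\infty)$. At $z_c$, the expressions of Theorem~\ref{thm:hh} have a singular term of order $|z-z_c|^{5/3}$ \cite{B80,Joyce}. Thus $z_c=\frac12(11+5\sqrt5)$ is the only singularity of the free energy on the positive axis.

\item {\em The hard hexagon entropy constant.}\\
At $z=1$, Theorem~\ref{thm:hh}~a) shows that the number of independent sets of the $k\times k$ triangular torus is $(1.395485\ldots+o(1))^{k^2}$. By the work of Joyce \cite{Joyce}, this constant is an algebraic number.
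\end{itemize}

Our results concern free energies only. Baxter's formulae for the order parameters and the correlation lengths require information on Gibbs states and subleading eigenvalues, and are not proven here.

\appendix

\section{Calculations with theta functions}\label{sec:theta}

\subsection*{Addition formulae}
Lemma~\ref{lem:uc} uses the classical identities \cite[Chs.~20, 21]{WW}
\begin{equation}\label{eq:addition}
\begin{aligned}
\te(\la)^2\te(u)^2-h(\la)^2h(u)^2&=\te(0)^2\,\te(\la+u)\te(\la-u),\\
h(\la)^2\te(u)^2-\te(\la)^2h(u)^2&=\te(0)^2\,h(\la+u)h(\la-u),
\end{aligned}
\end{equation}
and
\begin{align}\label{eq:three}
g(2\mu+v)g(2\mu-v)g(\mu)^2-g(\mu+v)g(\mu-v)g(2\mu)^2=g(3\mu)g(\mu)g(v)^2 .
\end{align}

\subsection*{The eight-vertex normalization}
Up to additive constants, the product formulae for $h$ and $\te$ give
\begin{align}\label{eq:logs}
\log h(u)=u-\sum_{j\geq1}\frac{\cosh\big(2j(\tau-u)\big)}{j\sinh(2j\tau)},\qquad
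\log\te(u)=-\sum_{j\geq1}\frac{\cosh(2ju)}{j\sinh(2j\tau)},
\end{align}
for $0<\Re u<2\tau$ and $|\Re u|<\tau$, respectively. For $\Re u=0$, it follows that
\begin{equation}\label{eq:inv}
\begin{aligned}
\log\frac{\rho(u)}{c(u)c(-u)}&=\log\frac{\te(0)^2h(\la-u)h(\la+u)}{\te(u)^2h(\la)^2}\\
&=-8\sum_{j\geq1}\frac{\sinh^2\big(j(\tau-\la)\big)\sinh^2(ju)}{j\sinh(2j\tau)}
=\log\frac{\kappa(u)\kappa(-u)}{c(u)c(-u)}.
\end{aligned}
\end{equation}
The last step uses $\sinh j(\la-u)-\sinh j(\la+u)=-2\cosh(j\la)\sinh(ju)$.

\subsection*{Conjugate modulus}
With $x$ and $w$ as in \eqref{eq:mult}, Jacobi's imaginary transformation reads
\[
g(v)=\text{const}\cdot e^{-2v^2/\epsilon}\,w^{-1/2}f(w)
\]
in both regimes. Indeed, both sides are odd entire functions of order two with the same simple zeros, and both change sign under $v\mapsto v+\pi$. Inserting this into \eqref{eq:add} and using \eqref{eq:f}, one obtains the weights \eqref{eq:mult} with
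\begin{itemize}
\item the common factor $e^{-2v^2/\epsilon}w^{-3/10}$ and the gauge $r=w^{-1/5}$ in regime I,
\item the common factor $e^{-2v^2/\epsilon}w^{-1/10}$ and the gauge $r=w^{-2/5}$ in regime II.
\end{itemize}

\subsection*{The hard square normalization}
With $y=x^j$ as before,
\begin{align}\label{eq:logf}
\log f(w)=\log Q(x^5)-\sum_{j\geq1}\frac{w^j+y^5w^{-j}}{j(1-y^5)},\qquad |x|^5<|w|<1 .
\end{align}
On the circle $|w|=\varrho$, the relations \eqref{eq:f} give
\[
\text{I:}\quad\Big|\frac{\om_2^2}{\om_4}\Big|=\frac{|f(w)|}{f(x^2)},\qquad\qquad
\text{II:}\quad\Big|\frac{\om_2^2}{\om_4}\Big|=\frac{|f(1/w)|}{x^{1/2}f(x)} .
\]
By \eqref{eq:logf}, the logarithms of the boundary values required in Lemma~\ref{lem:hhpair} have the form $b_0-\sum_jb(y)\cos(j\phi)/(j(1-y^5))$, with the following data.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
&\text{I},\ w=e^{i\phi}&\text{I},\ w=x^3e^{i\phi}&\text{II},\ w=e^{i\phi}&\text{II},\ w=x^{-3/2}e^{i\phi}\\\hline
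b_0&\log H&\log H&\log G&\log G-\frac12\log x\\
b(y)&y^2+y^3&y^2+y^3&y+y^4&y^{3/2}+y^{7/2}
\end{array}
\]
The real parts of \eqref{eq:kI} and \eqref{eq:kII} have the same Fourier coefficients.

Finally, \eqref{eq:zx}, \eqref{eq:kI}, and \eqref{eq:kII} show that at $w=w_0$,
\begin{align*}
\text{I:}\quad\frac\kappa{\om_1}&=\frac{H^2}G\exp\sum_{j\geq1}\frac1j\,\frac{-y^3(1+y)^2}{(1-y^5)(1+y^3)},\\
\text{II:}\quad\frac\kappa{\om_1}&=\frac{G^2}{x^{1/3}H}\exp\sum_{j\geq1}\frac1j\,\frac{-2y^2+y^3-y^5+2y^6}{(1-y^5)(1-y^3)}.
\end{align*}
The two rational functions of $y$ are equal to
\begin{gather*}
\frac{-y+y^2+y^3-y^4-2y^5}{1-y^5}+\frac{y-y^2-2y^3-y^4+y^5+2y^6}{1-y^6},\\
\frac{y-y^2-y^3+y^4-2y^5}{1-y^5}+\frac{-y-y^2+2y^3}{1-y^3},
\end{gather*}
respectively. Since
\[
\exp\sum_{j\geq1}\frac{y^k}{j(1-y^m)}=\prod_{l\geq0}\frac1{1-x^{k+ml}},
\]
this yields the products in Theorem~\ref{thm:hh}.

\end{document}
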